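\documentclass[12pt,leqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lm}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\bH}{\overline{H}}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Massey products, cyclic covers and the intersection lattice]{Massey products, cyclic covers\\ and the intersection lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Liu--Maxim--Wang related the Jordan blocks of Alexander modules over any field to Massey products. They deduced bounds for twisted Betti numbers, and showed that the mod $p$ Betti numbers of $p$-power cyclic covers of an arrangement complement are combinatorial when these products vanish. We put the bounds in an optimal form, and show that the vanishing hypothesis cannot be dropped. For every prime $p$, the intersection lattice determines neither the Jordan blocks nor these Massey products. For $m\geq2$, it determines the Betti numbers of $m$-fold cyclic covers over a field $\K$ if and only if $m=2=\operatorname{char}\K$. We also show that it does not determine the homology of rank one local systems in any degree at least two, nor the Betti numbers or the homology torsion of the Milnor fiber.
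\end{abstract}

\maketitle

\section{Introduction}

\subsection{Infinite cyclic covers}

Fix a field $\K$ and write $R=\K[t^{\pm1}]$. If $X$ is a connected finite CW complex, an epimorphism $\nu\colon\pi_1(X)\twoheadrightarrow\Z$ defines an infinite cyclic cover $X^\nu$, and the $R$-modules $H_i(X^\nu,\K)$ are the Alexander modules of $(X,\nu)$. Their Jordan blocks at the eigenvalue $1$ are governed by Massey products. Over $\C$ this is due to Pajitnov \cite{Paj}. Over an arbitrary field it is the main theorem of Liu--Maxim--Wang \cite[Theorem 1.1]{LMW}, proved with the equivariant spectral sequence of Papadima--Suciu \cite{PS}: the largest block in degree $i$ has size $k$ exactly when the longest non-zero product $\langle\eta,\dots,\eta,\omega\rangle$ with $\omega\in H^i(X,\K)$ has length $k+1$. Here $\eta$ is a cocycle pulled back from the circle and representing $\nu$. Throughout, Massey products are the ones associated to $\eta$ in the sense of \cite[Definition 3.4]{LMW}.

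Suppose that $X$ is the complement of a projective hyperplane arrangement. Then $\nu$ assigns an integer \emph{weight} to each hyperplane, namely its value on the meridian. We call two weighted arrangements \emph{combinatorially equivalent} if some weight-preserving bijection between them induces an isomorphism of intersection lattices. An invariant is \emph{combinatorial} if it agrees on equivalent arrangements. The cohomology ring is combinatorial \cite{OT}, while the fundamental group is not \cite{Ry}. Whether the Massey products over $\F_p$ are combinatorial is asked in \cite[Section 5]{LMW}.

Our main result computes an Alexander module for a family of equivalent arrangements. Put $[n]=1+t+\dots+t^{n-1}$, with $[0]=0$.

\begin{theorem}\label{main}
For every $N\geq2$ there are combinatorially equivalent arrangements $\sA_0,\dots,\sA_{N-1}$ of $4N+8$ hyperplanes in $\PP^5$, with all weights equal to $\pm1$, such that $\sA_h$ is defined over $\Q(e^{2\pi ih/N})$ and its complement $M_h$ satisfies
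\[
(t-1)H_i(M_h^\nu,\K)=0\ \text{ for } i\leq3,\qquad
(t-1)H_4(M_h^\nu,\K)\cong R/\big([N],\,t^h-1\big).
\]
This holds for every field $\K$, and also for $\K=\Z$.
\end{theorem}

The question of \cite{LMW} therefore has a negative answer for these products at every prime, and the discrepancy can be arbitrarily large.

\begin{cor}\label{massey}
Let $N=p^r>2$ with $p$ prime. Then $H_4(M_h^\nu,\F_p)$ has exactly one Jordan block of size greater than $1$. Its eigenvalue is $1$ and its size is $\min\{N,\,1+\gcd(h,N)\}$. In particular, $M_1$ carries a non-zero triple Massey product over $\F_p$, while on $M_0$ all Massey products of length $3,\dots,N$ vanish.
\end{cor}

\subsection{Finite cyclic covers and local systems}

Let $X^{(m)}$ be the $m$-fold cover given by $\nu$ modulo $m$. For $\lambda\in\C^*$, let $L_\lambda$ be the rank one local system with monodromy $\lambda^\nu$. For arrangement complements, Yoshinaga \cite{Yos} proved that $b_i(X^{(2)},\F_2)$ is combinatorial. By \cite[Proposition 1.4]{LMW}, so is $b_i(X^{(p^r)},\F_p)$ when the higher Massey products vanish. The general question is recorded as open in \cite{LX,Xie}. We show that Yoshinaga's case is the only one which needs no hypothesis.

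\begin{theorem}\label{covers}
Let $m\geq2$ and let $\K$ be a field. The Betti numbers $b_i(X^{(m)},\K)$ of arrangement complements are combinatorial for all $i$ if and only if $m=2$ and $\operatorname{char}\K=2$. Moreover, for every root of unity $\lambda\neq1$, the number $b_4(X,L_\lambda)$ is not combinatorial.
\end{theorem}

Thus the Massey products carry information which the lattice lacks, and one would like to know exactly how they enter the Betti numbers. Let $X$ again be any connected finite CW complex and take $\K=\F_p$. Denote by $\beta_i^{(k)}$ the dimension of the term $E_k^{a,i-a}$, for $a\gg0$, of the spectral sequence of \cite[Section 3]{LMW}. Then $\beta_i^{(1)}=b_i(X,\F_p)$, and $\beta_i^{(2)}$ is the Aomoto Betti number $\beta_i=\dim H^i(H^*(X,\F_p),[\eta]\cup-)$. In general, $\beta_i^{(k)}$ is what remains after the products of length at most $k$ are taken into account.

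\begin{theorem}\label{bound}
We have $b_i(X^{(p^r)},\F_p)=\sum_{k=1}^{p^r}\beta_i^{(k)}$. If $\lambda$ has order $p^r>1$ and $e=p^{r-1}(p-1)$, then
\begin{equation}\label{ineq}
b_i(X,L_\lambda)\leq\min\Big\{\beta_i^{(e)},\ \ \beta_i^{(e+1)}+b_i(X,\F_p)-b_i(X,\C)\Big\}.
\end{equation}
For every $p^r$, neither of the indices $e$ and $e+1$ can be increased.
\end{theorem}

\begin{rmk}
The first formula is a direct refinement of \cite[Propositions 1.3 and 1.4]{LMW}. Inequality \eqref{ineq} implies all three assertions of \cite[Theorem 1.5]{LMW}, which concern $r=1$. For $p^r>2$ it gives the bound $b_i(X,L_\lambda)\leq\beta_i$ of \cite[Theorem C]{PS} with no assumption on the torsion of $H_*(X,\Z)$. The proof uses the reduction modulo $p$ of the cyclotomic polynomial. Suciu \cite{Su} uses the same congruence to produce Jordan blocks modulo $p$ from eigenvalues of $p$-power order.
\end{rmk}

\subsection{Milnor fibers and arrangements of planes}

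It is a long-standing problem whether the intersection lattice determines the Betti numbers of the Milnor fiber, or the torsion in its homology; see \cite{GV,Sug,Xie}. Sugawara \cite{Sug} recently gave a negative answer for topological line arrangements by knotting the lines. The following examples are complex hyperplane arrangements.

\begin{theorem}\label{milnor}
There are two central arrangements of $16$ hyperplanes in $\C^6$, defined over $\Q$ and with isomorphic intersection lattices, whose Milnor fibers satisfy $b_4(F_0,\C)=b_4(F_1,\C)+1$. The torsion subgroups of $H_4(F_0,\Z)$ and $H_4(F_1,\Z)$ are not isomorphic.
\end{theorem}

For $\lambda=-1$, a second construction lowers the degree to two.

\begin{theorem}\label{planes}
There are two combinatorially equivalent weighted arrangements of $10$ planes in $\PP^3$, defined over $\Q$, whose complements $U_{\pm}$ satisfy $b_2(U_+,L_{-1})=1$ and $b_2(U_-,L_{-1})=0$. Consequently, for every $i\geq2$, the jump locus of $H_i(X,L)$ for rank one local systems $L$ is not determined by the intersection lattice.
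\end{theorem}

We do not settle the case $i=1$, which is the case of line arrangements.

The parameter $h$ in Theorem \ref{main} is an instance of the linking invariant of line arrangements due to Artal--Florens--Guerville-Ball\'e \cite{AFG}. That invariant is known not to be combinatorial \cite{GB,GV}, and for $N=2$ the line arrangements used below are of the same kind as the pair of $13$ lines found by Guerville-Ball\'e--Viu-Sos \cite{GV}. As noted in \cite{GV}, twisted cohomology does not distinguish their pairs. The new step is Proposition \ref{key}, which makes the linking invariant visible in an Alexander module of an arrangement of higher rank. That arrangement is obtained from a parallel connection by deleting the base elements. Parallel connections were used by Denham--Suciu \cite{DS} to produce torsion in Milnor fiber homology.

\section{Alexander modules and the linking invariant}\label{sec2}

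In this section $\K$ is a field or $\Z$, and $s=t-1$. A space $S$ with a map $g\colon S\to\C^*$ has the possibly disconnected cover $\widetilde S=\{(x,\theta): e^{2\pi i\theta}=g(x)\}$. Its singular chains form a complex of free $R$-modules, whose reduction modulo $s$ is the chain complex of $S$. We set
\[
\bH_k(S)=H_k(\widetilde S,\K)/\ker(s)\ \cong\ s\,H_k(\widetilde S,\K),
\]
and similarly for pairs. A product of spaces carries the product of the maps, so that its chain complex is, up to homotopy, the tensor product over $R$. If $S$ is path connected and $g_*\pi_1(S)=n\Z$ with $n\geq0$, then $\bH_0(S)=R/([n])$.

Let $P=\C\setminus\{0,1\}$, with coordinate $w$.

\begin{lm}\label{kunneth}
\textup{(a)} If $\C^*$ carries the identity map, then $\bH_*(S\times\C^*)=0$.

\textup{(b)} If the map $P\to\C^*$ is onto on $\pi_1$, then $\bH_{k-1}(S)\cong\bH_k(S\times P)$, and cycles supported over $S\times\{\mathrm{pt}\}$ vanish in $\bH_*(S\times P)$. For the map $w$, the isomorphism is the cross product with a small positive circle $\gamma$ around $1$, lifted near $\theta=0$.
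\end{lm}

\begin{proof}
The complex of $\C^*$ is $E=(R\xrightarrow{s}R)$. Multiplication by $s$ is null-homotopic on $E$, hence on any tensor product with $E$. This gives (a). In (b), the free group $\pi_1(P)$ has a basis mapping to $1,0\in\Z$. So the complex of $P$ is the direct sum of $E$ and a copy of $R$ in degree one. For the map $w$, this copy is generated by $\gamma$.
\end{proof}

The functors $\bH_k$ do not form a homology theory, but they have exact sequences in the situations that we need. The next lemma is a form of a known exactness criterion for the d\'ecalage functor, see \cite[Section 5]{Bh}. We include the proof.

\begin{lm}\label{exact}
Let $U\subset V\subset W$, and assume that $H_*(V,U;\K)\to H_*(W,U;\K)$ is onto. For any map $W\to\C^*$ there is a long exact sequence
\[
\cdots\to\bH_{k+1}(W,V)\xrightarrow{\partial}\bH_k(V,U)\xrightarrow{\iota}\bH_k(W,U)\to\bH_k(W,V)\xrightarrow{\partial}\cdots,
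\]
where $\partial$ and $\iota$ are induced by the usual boundary and inclusion maps.
\end{lm}

\begin{proof}
For a complex $(C,d)$ without $s$-torsion, let $\overline C=\{c\in C: dc\in sC\}$, with differential $d/s$. It has the same cycles as $C$, and a cycle $z$ bounds in $\overline C$ if and only if $sz$ bounds in $C$. Hence $H_*(\overline C)=H_*(C)/\ker(s)$.

Add a contractible free complex to the source of $C_*(\widetilde V,\widetilde U)\to C_*(\widetilde W,\widetilde U)$ to get a surjection $q\colon C\to C'$. Its kernel $K$ satisfies $H_k(K)\cong H_{k+1}(\widetilde W,\widetilde V)$, compatibly with the boundary map. It is enough to show that $0\to\overline K\to\overline C\to\overline{C'}\to0$ is exact.

Since $C'$ has no $s$-torsion, $K\cap\overline C=\overline K$. Modulo $s$, the map $q$ is onto on chains and on homology, hence on cycles. So for $c'\in\overline{C'}$ there is $c\in\overline C$ with $c'-q(c)=s\,q(c_1)$ for some $c_1\in C$. Then $c+sc_1\in\overline C$ maps to $c'$.
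\end{proof}

We will check the hypothesis using the following consequence of deletion and restriction \cite[Section 5.4]{OT}:
\begin{itemize}
\item[$(*)$] If $V$ is obtained from an arrangement complement $W$ by removing further hyperplanes, then $H_*(V,\K)\to H_*(W,\K)$ is onto.
\end{itemize}

Let $B\subset\PP^2$ be the complement of lines $\Lambda_j(x_1,x_2,x_3)=0$, none of which passes through a vertex of the triangle $x_1x_2x_3=0$. Let $X\subset\PP^5$ be the complement of the hyperplanes
\begin{equation}\label{lift}
y_i=0,\quad z_i=0\quad(i=1,2,3),\qquad\Lambda_j(y_1-z_1,\,y_2-z_2,\,y_3-z_3)=0.
\end{equation}
We work in the affine charts $\Lambda_1=1$, and define $\pi\colon X\to B$ by $x_i=y_i-z_i$.

For $I\subsetneq\{1,2,3\}$, let $B_I\subset B$ be the locus where $x_i=0$ exactly for $i\in I$, and let $X_I=\pi^{-1}(B_I)$. The coordinates $z_i$ for $i\in I$ and $w_i=y_i/z_i$ for $i\notin I$ give
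\begin{equation}\label{strata}
X_I\cong B_I\times(\C^*)^{|I|}\times P^{3-|I|}.
\end{equation}
Fix $c=\pm1$ and a rational function of degree zero
\[
\psi=\prod_j\Lambda_j(y-z)^{m_j}\prod_{i=1}^3y_iz_i^{\,c}\colon X\to\C^*,
\]
where some $m_j$ equals $\pm1$. On $X_I$ we have $y_iz_i^c=z_i^{1+c}$ for $i\in I$, and $y_iz_i^c=x_i^{1+c}w_i(w_i-1)^{-1-c}$ for $i\notin I$. So $\psi$ is a product of functions on the factors of \eqref{strata}, and Lemma \ref{kunneth} gives
\begin{equation}\label{shift}
\bH_k(X_I)\cong\bH_{k-3+|I|}\big(B_I\times(\C^*)^{|I|}\big).
\end{equation}

The divisors $Z_i=X\cap\{y_i=z_i\}$ meet transversally, and $Z_i\setminus X_i$ is the disjoint union of the two strata $X_{ij}$. Taking tubes around these strata inside $Z_i$ defines
\[
\tau\colon\bigoplus_{i<j}\bH_1(X_{ij})\longrightarrow\bigoplus_i\bH_2(X_i)\cong\bigoplus_i\bH_0(B_i\times\C^*).
\]

\begin{lm}\label{sequence}
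We have $\bH_k(X)=0$ for $k\leq3$, and there is an exact sequence
\[
\bH_1(B_\emptyset)\cong\bH_4(X_\emptyset)\xrightarrow{\iota}\bH_4(X)\to\coker\tau\to0.
\]
\end{lm}

\begin{proof}
Let $X'=X\setminus\bigcup X_{ij}$. With constant or twisted coefficients, there are Thom isomorphisms
\[
H_k(X',X_\emptyset)\cong\bigoplus H_{k-2}(X_i),\qquad H_k(X,X')\cong\bigoplus H_{k-4}(X_{ij}).
\]
Under them, the $i$-th component of the boundary map of the triple $(X,X',X_\emptyset)$ is the boundary map of the pair $(Z_i,X_i)$, that is, the tube map on the two summands involving $i$. With constant coefficients, the latter is injective by $(*)$. Hence the boundary map of the triple is injective, and $H_*(X',X_\emptyset;\K)\to H_*(X,X_\emptyset;\K)$ is onto. Lemma \ref{exact} now gives exact sequences
\[
\bigoplus\bH_{k-3}(X_{ij})\to\bigoplus\bH_{k-2}(X_i)\to\bH_k(X,X_\emptyset)\to\bigoplus\bH_{k-4}(X_{ij}).
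\]
By \eqref{shift}, the last term vanishes for $k\leq4$ and the second for $k\leq3$. So $\bH_k(X,X_\emptyset)$ is zero for $k\leq3$, and equals $\coker\tau$ for $k=4$.

Since some $m_j=\pm1$, we have $\bH_0(B_\emptyset)=0$, and thus $\bH_k(X_\emptyset)=0$ for $k\leq3$. We conclude by applying $(*)$ and Lemma \ref{exact} to $\emptyset\subset X_\emptyset\subset X$.
\end{proof}

Now take $c=-1$. Then $\psi=(f\circ\pi)\prod y_i/z_i$, where $f=\prod\Lambda_j^{m_j}\colon B\to\C^*$. Define $n_i\geq0$ by $f_*\pi_1(B_i)=n_i\Z$. Choose a loop in $B$ made of three paths joining the vertices, one in each side of the triangle, and let $h$ be the winding number of $f$ along it.

\begin{prop}\label{key}
If $c=-1$ and $\bH_1(B)=0$, then $\bH_4(X)\cong R/\big([n_1],[n_2],[n_3],\,t^h-1\big)$.
\end{prop}

\begin{proof}
We first show that the map $\iota$ in Lemma \ref{sequence} is zero. By $(*)$ and Lemma \ref{exact}, the map $\partial\colon\bH_2(B,B_\emptyset)\to\bH_1(B_\emptyset)$ is onto. Its source is generated by lifts of small discs $\Delta$ transverse to some $B_i$, with coordinate $x_i$. Hence $\bH_4(X_\emptyset)$ is generated by cycles lying over the spaces
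\[
\pi^{-1}(\Delta)\cong\{(y_i,z_i)\in(\C^*)^2:|y_i-z_i|\leq\delta\}\times P^2.
\]
Positive scaling, which preserves $y_i/z_i$, deformation retracts $(\C^*)^2$ onto the first factor. Also, $f$ is null-homotopic on $\Delta$. By Lemma \ref{kunneth}(a), $\bH_*(\pi^{-1}(\Delta))=0$. So $\iota=0$ and $\bH_4(X)\cong\coker\tau$.

Next we compute $\tau$, reading indices modulo $3$. Write $\gamma_j$ for the cycle $\gamma$ in the coordinate $w_j$. For $b\in\widetilde B_i$, put
\[
g_i(b)=b\times\{z_i=1\}\times\gamma_{i+1}\times\gamma_{i+2}.
\]
This class generates $\bH_2(X_i)\cong R/([n_i])$. It depends only on the path component of $b$, and $g_i(tb)=t\,g_i(b)$. We extend $g_i$ to the points over the two vertices by local constancy.

Let $v\in\widetilde B$ lie over the vertex $x_i=x_{i+1}=0$. Then $\bH_1(X_{i,i+1})\cong R$ is generated by $v\times\{z_i=z_{i+1}=1\}\times\gamma_{i+2}$. The tube around this cycle in $X_i$ is the torus
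\[
z_i=1,\qquad x_{i+1}=w_{i+1}-1,\qquad(w_{i+1},w_{i+2})\in\gamma\times\gamma.
\]
It is homologous to $g_i(v)+\mu\times\{z_i=1\}\times\{\mathrm{pt}\}\times\gamma_{i+2}$, where $\mu\subset\widetilde B_i$ is a small loop around $v$. The second term vanishes in $\bH_2(X_i)$ by Lemma \ref{kunneth}(b). In the same way, the tube in $X_{i+1}$ has class
\[
v\times\{z_{i+1}=1\}\times\gamma_i\times\gamma_{i+2}=-g_{i+1}(v).
\]
So $\coker\tau$ is obtained by imposing $g_i(v)=g_{i+1}(v)$ over each vertex.

Lift the chosen loop to $\widetilde B$, and let $g_1,g_2,g_3$ be the values taken on its three paths. The three relations become $g_1=g_2$, $g_2=g_3$ and $g_3=t^{\pm h}g_1$. The assertion follows.
\end{proof}

\section{A family of arrangements}\label{sec3}

Fix $N\geq2$ and $0\leq h<N$. Put $\rho=2$ and $\sigma=2e^{-2\pi ih/N}$, so that $\rho^N=\sigma^N$. Write $\Lambda(a,b)=ax_1+bx_2+x_3$. For parameters $\alpha,\beta$, consider
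\begin{equation}\label{f}
f_h=\frac{\Lambda(\rho^N,\rho^N)}{\Lambda(1,1)}\cdot
\prod_{k=0}^{N-1}\frac{\Lambda(\rho^k,\alpha\rho^k)}{\Lambda(\rho^{k+1},\alpha\rho^k)}\cdot
\prod_{k=0}^{N-1}\frac{\Lambda(\beta\sigma^k,\sigma^k)}{\Lambda(\beta\sigma^k,\sigma^{k+1})}.
\end{equation}

\begin{lm}\label{lattice}
For general $\alpha,\beta\in\Q$, the $4N+2$ lines in \eqref{f} are distinct, and the intersection lattice which they form with $x_1,x_2,x_3$ does not depend on $h$. Three of the lines $\Lambda(a,b)$ are concurrent only if they have the same ratio $b/a$.
\end{lm}

\begin{proof}
Finitely many determinants are involved, so we may treat $\alpha,\beta$ as indeterminates. Let $S_0,S_1,S_2\subset(\C^*)^2$ be the sets of points $(a,b)$ occurring in the three factors of \eqref{f}. No line passes through a vertex of the triangle. Two lines meet on $x_1=0$, $x_2=0$ or $x_3=0$ exactly when they have the same $b$, $a$ or $b/a$, respectively. Since $|\rho|=|\sigma|=2$, the points are distinct, and these coincidences are the same for all $h$.

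Three lines are concurrent when the three points $(a,b)$ are collinear. The points lie on five distinct lines through the origin, of slopes $1,\alpha,\alpha/\rho,1/\beta,\sigma/\beta$. We must exclude a collinear triple with three different slopes. Such a triple has at most one point in $S_0$, and at most two in each of $S_1$ and $S_2$.

Suppose that exactly one point is in $S_1$. It moves vertically with $\alpha$ while the other two stay fixed, so all three have the same abscissa. This is impossible, because one of them is in $S_2$ and its abscissa involves $\beta$. The case of exactly one point in $S_2$ is symmetric.

Up to this symmetry, there remains a point $(d,d)\in S_0$ together with two points of $S_1$, of abscissas $a$ and $a'$. Setting $\alpha=0$ in the determinant gives $a=a'$, and hence $a=a'=d\in\{1,\rho^N\}$. But each of these two abscissas occurs only once in $S_1$.
\end{proof}

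\begin{proof}[Proof of Theorem \ref{main}]
Let $B$ be the complement of the lines in \eqref{f}. Let $\sA_h$ be the arrangement \eqref{lift}, with the weights given by $\psi=f_h(y-z)\prod y_i/z_i$.

Use $x_i=y_i-z_i$ and $z_i$ as coordinates. The rank of a set of forms from \eqref{lift} is then a sum of two terms. The first is the number of $i$ for which the set contains $y_i$ or $z_i$. The second is the rank of its forms $\Lambda_j$ together with those $x_i$ for which it contains both $y_i$ and $z_i$. By Lemma \ref{lattice}, the $\sA_h$ are combinatorially equivalent.

By the same lemma, $\Lambda(1,1)$ meets the other lines of \eqref{f} only in double points. The Oka--Sakamoto theorem \cite{OS} says that if affine plane curves of degrees $d_1,d_2$ meet in $d_1d_2$ distinct points, then the fundamental group of the complement of their union is the product of the two groups. Applying it with a generic line at infinity, we see that the meridian of $\Lambda(1,1)$ is central in $\pi_1(B)$. This meridian has weight $-1$, so $t$ acts trivially on $H_1(\widetilde B)$. Hence $\bH_1(B)=0$.

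On $x_1=0$ and on $x_2=0$ the product \eqref{f} telescopes to $1$. So $n_1=n_2=0$, and these sides do not contribute to the winding number. On $x_3=0$ we have $f_h=g^N$, where
\[
g=\rho\,\frac{(x_1+\alpha x_2)(\beta x_1+x_2)}{(\rho x_1+\alpha x_2)(\beta x_1+\sigma x_2)}.
\]
Since $g$ has a simple zero, $n_3=N$. At the two vertices, $g$ takes the values $1$ and $\rho/\sigma=e^{2\pi ih/N}$. The winding number of $f_h$ around the triangle is therefore $\pm h$ modulo $N$. As $[N]$ divides $t^N-1$, the theorem follows from Lemma \ref{sequence} and Proposition \ref{key}.
\end{proof}

\begin{rmk}
The product $M_h\times P$ is again an arrangement complement. By Lemma \ref{kunneth}, repeating this moves the module $R/([N],t^h-1)$ to any prescribed degree $i\geq4$.
\end{rmk}

\section{Massey products. Betti bounds. Finite covers}\label{sec4}

We recall the decomposition used in the proof of \cite[Theorem 1.1]{LMW}. Over $\widehat R=\F_p[[s]]$, the chain complex of $X^\nu$ is a direct sum of copies of $\widehat R$ and of complexes $\widehat R\xrightarrow{s^j}\widehat R$. For $j\geq1$, a summand of the second kind in degrees $i+1,i$ is a Jordan block of size $j$ in $H_i$. It contributes only to the differential $d_j$, which is the Massey product of length $j+1$ on degree $i$. In particular,
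\begin{equation}\label{beta}
\beta_i^{(k)}=\rk_R H_i+\#\{\text{blocks of size $\geq k$ at the eigenvalue $1$ in $H_i$ and $H_{i-1}$}\},
\end{equation}
where $H_i=H_i(X^\nu,\F_p)$.

\begin{proof}[Proof of Corollary \ref{massey}]
Over $\F_p$ we have $[N]=s^{N-1}$. For $h\neq0$, the polynomial $t^h-1$ vanishes to order $\gcd(h,N)$ at $t=1$. So $sH_4\cong R/(s^j)$ with $j=\min\{N-1,\gcd(h,N)\}$, which is the first assertion. The blocks in degrees $\leq3$ have size $1$. There are none in degrees $\geq5$, because $M_h$ is homotopy equivalent to a complex of dimension $5$. The large block has size $2$ for $h=1$ and size $N$ for $h=0$, which gives the statement on Massey products.
\end{proof}

\begin{proof}[Proof of Theorem \ref{covers}]
The case $m=2=\operatorname{char}\K$ is Yoshinaga's theorem \cite{Yos}. For the converse take $N=m$, and write $H_i=H_i(M_h^\nu,\K)$. The Wang sequence gives
\[
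b_4(M_h^{(m)},\K)=\dim H_4/(t^m-1)H_4+\dim\ker(t^m-1\mid H_3).
\]
Subtract the same formula with $m$ replaced by $1$. Since $sH_3=0$, we get
\[
b_4(M_h^{(m)},\K)-b_4(M_h,\K)=\dim sH_4/[m]sH_4=\dim R/([m],t^h-1).
\]
For $h=0$ this is $m-1$. For $h=1$ it is $1$ if $m=0$ in $\K$, and $0$ otherwise. The two values differ unless $m=2=\operatorname{char}\K$, while $b_4(M_h,\K)$ is combinatorial.

Finally, let $\lambda$ have order $N$. Theorem \ref{main} and the universal coefficient theorem give $b_4(M_0,L_\lambda)=1$ and $b_4(M_1,L_\lambda)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bound}]
The mod $p$ chain complex of $X^{(p^r)}$ is the reduction of the above complex modulo $s^{p^r}$. A free summand contributes $p^r$ to the Betti number in its degree. A block of size $j$ contributes $\min\{j,p^r\}$ in each of its two degrees. Now \eqref{beta} gives the first formula.

Next extend the cellular chain complex of $X^\nu$ to the local ring $A=\Z_p[[s]]$, where $\Z_p$ denotes the $p$-adic integers. After contractible summands are removed, the boundary matrices $D_i$ have entries in $(p,s)$, and the term of degree $i$ has rank $b=b_i(X,\F_p)$. For a matrix $D$ over $A$, let $r_k(D)$ be the minimal number of generators of its image over $A/(p,s^k)$. This is the number of elementary divisors $s^j$ of $D$ modulo $p$ with $j<k$. Writing $D(\lambda)$ for the value at $t=\lambda$, we have
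\[
\beta_i^{(k)}=b-r_k(D_i)-r_k(D_{i+1}),\qquad
b_i(X,L_\lambda)=b-\rk D_i(\lambda)-\rk D_{i+1}(\lambda).
\]

The ring $\mathcal O=\Z_p[\lambda]$ is a discrete valuation ring. Since $\Phi_{p^r}(t)\equiv s^e$ modulo $p$, we have $\mathcal O/p=A/(p,s^e)$. The image of $D(\lambda)$ is free over $\mathcal O$ and surjects onto the image modulo $p$. So
\[
\rk D(\lambda)\geq r_e(D),
\]
which proves the first bound.

Let $q_i=\rk D_i(1)$. After column operations over $\Z_p$ we have $D_i=(sD'\mid D'')$, where $D''$ has $q_i$ columns. Then
\[
\rk D_i(\lambda)\geq\rk D'(\lambda)\geq r_e(D')=r_{e+1}(sD')\geq r_{e+1}(D_i)-q_i.
\]
Since $q_i+q_{i+1}=b_i(X,\F_p)-b_i(X,\C)$, the second bound follows.

For sharpness, let $X=(S^1\vee S^2)\cup e^3$, attached along $u\in\pi_2(S^1\vee S^2)=\Z[t^{\pm1}]$. If $u=\Phi_{p^r}$, then $b_2(X,L_\lambda)=1$ and $\beta_2^{(e+1)}=0$. If $u=s\,\Phi_{p^r}$, then $H_*(X,\Z)$ is torsion free, $b_2(X,L_\lambda)=1$ and $\beta_2^{(e+2)}=0$.
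\end{proof}

\begin{proof}[Proof of Theorem \ref{milnor}]
Take $N=2$ and $h\in\{0,1\}$, and let $Q$ be the product of the $16$ forms of $\sA_h$. The Milnor fiber $F_h=\{Q=1\}$ is the $16$-fold cover of $X=M_h$ defined by $\psi=Q/\Lambda_1^{16}$. We use this function throughout the proof, so $c=1$. It has degree $2$ on the factor $\C^*$ of $X_i$, so $t+1$ kills $\bH_0(B_i\times\C^*)$. By Lemma \ref{sequence},
\begin{equation}\label{mf}
\bH_k(X)=0\ \text{ for }k\leq3,\qquad
(t+1)\cdot\coker\big(\bH_1(B_\emptyset)\to\bH_4(X)\big)=0.
\end{equation}

We claim that $\beta_1(B_\emptyset)=0$ over $\F_2$. The space $B_\emptyset$ is the complement of ten lines $\Lambda_j$ of odd weight and three sides of weight $2$. So $[\eta]=\sum e_j$ in the Orlik--Solomon algebra, whose degree two part is a direct sum over the intersection points. Each $\Lambda_j$ contains three triple points, one on each side, and meets the six remaining lines $\Lambda_k$ in double points.

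Suppose that $[\eta]\,\omega=0$ with $\omega$ of degree one. A double point forces the coefficients of $e_j$ and $e_k$ in $\omega$ to agree, and a $6$-regular graph on ten vertices is connected. After subtracting a multiple of $[\eta]$, we may thus assume $\omega=\sum a_ie_{x_i}$. At a triple point on $x_i=0$ we get $0=a_i(e_j+e_k)e_{x_i}=a_ie_je_k$. Hence $\omega=0$, which proves the claim.

Over $\C$ we have $b_i(F_h,\C)=\sum_{\lambda^{16}=1}b_i(X,L_\lambda)$. For $i\leq3$ only $\lambda=1$ contributes, by \eqref{mf}. For $\lambda\neq\pm1$, the claim and Theorem \ref{bound} give $b_1(B_\emptyset,L_\lambda)=0$. Localizing \eqref{mf} at $t=\lambda$ then gives $b_4(X,L_\lambda)=0$. The local system $L_{-1}$ has monodromy $-1$ around every hyperplane, so it is the one considered in the proof of Theorem \ref{covers}. It contributes $1$ to $b_4$ for $h=0$, and $0$ for $h=1$. This proves the first assertion.

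Over $\F_2$, the claim and \eqref{beta} show that $\bH_1(B_\emptyset)$ vanishes after localization at $t=1$. By \eqref{mf}, $s^2$ then kills the localized Alexander modules of $X$ in degrees $\leq4$. So $\beta_i^{(k)}=0$ for $k\geq3$ and $i\leq4$, and Theorem \ref{bound} gives
\[
b_i(F_h,\F_2)=b_i(X,\F_2)+\beta_i\qquad(i\leq4).
\]
This does not depend on $h$. By the universal coefficient theorem, $H_4(F_1,\Z)$ has one more cyclic summand of $2$-power order than $H_4(F_0,\Z)$.
\end{proof}

\section{Arrangements of ten planes}\label{sec5}

In this section we detect twisted cohomology through linear relations among classes of lines on which the local system is trivial. Compare Artal's method for line arrangements \cite{Art}.

Let $T=\{x_0x_1x_2x_3\neq0\}\subset\PP^3$, and let $L$ be the sign local system of the double cover $w^2=x_1x_2x_3/x_0^3$. The group $G=G_1\times G_2\times G_3=(\C^*)^3$ acts on this cover by
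\[
(a,b,c)\cdot\big((x_0:x_1:x_2:x_3),\,w\big)=\big((x_0:bc\,x_1:ac\,x_2:ab\,x_3),\,abc\,w\big).
\]
So $G$ acts on the pair $(T,L)$. The element $(-1,-1,-1)$ acts trivially on $T$ and by $-1$ on $L$.

Let $\Pi=T\cap\{x_0+x_1+x_2+x_3=0\}$. For $\varepsilon=\pm1$, define $v_1,\dots,v_7\in G$ to be
\[
(1,1,1),\ (a,1,1),\ (a,b,1),\ (a,b,c),\ (\varepsilon,b,c),\ (\varepsilon,\varepsilon,c),\ (\varepsilon,\varepsilon,\varepsilon).
\]
Put $\Pi_k=v_k^{-1}\Pi$, so that $\Pi_7=\Pi_1$. The equations of $\Pi_1,\dots,\Pi_6$ are the rows of
\begin{equation}\label{matrix}
\begin{pmatrix}
1&1&1&1\\
1&1&a&a\\
1&b&a&ab\\
1&bc&ac&ab\\
1&bc&\varepsilon c&\varepsilon b\\
1&\varepsilon c&\varepsilon c&1
\end{pmatrix}.
\end{equation}
Let $U_\varepsilon=T\setminus\bigcup\Pi_k$. Give the coordinate planes the weights $1,1,-1,-1$ and the $\Pi_k$ weight $0$, so that $L=L_{-1}$.

\begin{lm}\label{minors}
For general $a,b,c\in\Q$, the only vanishing minors of \eqref{matrix} are two $2\times2$ minors for each pair of cyclically consecutive rows, in positions independent of $\varepsilon$. Hence the two arrangements are combinatorially equivalent.
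\end{lm}

\begin{proof}
Treat $a,b,c$ as indeterminates, and number the columns from $0$ to $3$. Translating by $v_2$ and permuting $x_1,x_2,x_3$ cyclically shifts the rows by one, and replaces $(a,b,c)$ by $(b,c,\varepsilon/a)$. So it is enough to consider sets of rows up to cyclic shift.

Rows $3$ and $4$ each have four distinct entries. Thus the pairs $\{1,3\}$ and $\{1,4\}$ have no vanishing minor, and the pair $\{1,2\}$ has exactly two.

Rows $1,2$ span the same space as $(1,1,0,0)$ and $(0,0,1,1)$. Every other row $\xi$ has $\xi_0\neq\xi_1$ and $\xi_2\neq\xi_3$. So the triples $\{1,2,k\}$ have no vanishing $3\times3$ minor. The remaining triple is $\{1,3,5\}$. If column $2$ or $3$ is omitted, the coefficient of $a$ in its minor is a monomial times $bc-1$. If column $0$ or $1$ is omitted, the value at $a=0$ is a monomial times $b-c$.

Rows $1,2,3$ span the hyperplane $a(\xi_0-\xi_1)=\xi_2-\xi_3$, which contains neither row $4$ nor row $5$. The remaining quadruple is $\{1,2,4,5\}$. Its span contains the independent vectors $(1,1,0,0)$, $(0,0,1,1)$, $(1,bc,0,0)$ and $(0,0,c,b)$.
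\end{proof}

\begin{proof}[Proof of Theorem \ref{planes}]
For $i=1,2,3$, let $\ell_i=\Pi\cap\{x_0+x_i=0\}\cong\C^*$. This line is preserved by $G_i$, and $L$ is trivial on it. The functions $x_0/(x_0+x_1)$ and $x_2/(x_2+x_3)$ identify $\Pi\setminus\ell_1$ with $P\times P$, and $L$ is non-trivial on both factors. So $H^q(\Pi\setminus\ell_1,L)=0$ for $q\leq1$, and $\chi(\Pi)=1$. By the Gysin sequence and by symmetry, $H^q(\Pi,L)=0$ for $q\leq1$, and each Gysin map
\[
H^0(\ell_i,L)\to H^2(\Pi,L)\cong\C
\]
is an isomorphism. Fix $0\neq u\in H^2(\Pi,L)$, and let $u_i\in H^0(\ell_i,L)$ be its preimage.

By Lemma \ref{minors}, $\bigcup\Pi_k$ has normal crossings in $T$. The Leray spectral sequence of $U_\varepsilon\subset T$ therefore reads
\[
E_2^{q,m}=\bigoplus_{|I|=m}H^q\Big(\bigcap_{k\in I}\Pi_k,\,L\Big)\Longrightarrow H^{q+m}(U_\varepsilon,L),
\]
and $d_2$ is the alternating sum of the Gysin maps. We have $H^*(T,L)=0$ and $E_2^{0,1}=E_2^{1,1}=0$. Hence $H^q(U_\varepsilon,L)=0$ for $q\leq1$, and
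\[
H^2(U_\varepsilon,L)=\ker\big(d_2\colon E_2^{0,2}\to E_2^{2,1}\big).
\]

The classes $v_k^*u$, for $1\leq k\leq6$, form a basis of $E_2^{2,1}$. Two non-consecutive planes meet in a line which crosses the coordinate planes at four distinct points. So $L$ has no non-zero section there. For $i\equiv k$ modulo $3$ we have $v_{k+1}v_k^{-1}\in G_i$, and therefore
\[
\Pi_k\cap\Pi_{k+1}=v_k^{-1}\ell_i=v_{k+1}^{-1}\ell_i.
\]
Since $G_i$ is connected, it fixes $u_i$, and so $v_k^*u_i=v_{k+1}^*u_i$. These six sections form a basis of $E_2^{0,2}$, and $d_2$ sends them to $\pm(v_k^*u-v_{k+1}^*u)$. Finally, $v_7^*u=\varepsilon\,v_1^*u$. So the kernel has dimension $1$ for $\varepsilon=1$, and is zero for $\varepsilon=-1$.

For $i>2$, take the product with $P^{i-2}$, with a non-trivial local system on each factor, and apply the K\"unneth formula.
\end{proof}

We close with a consequence for the cohomology ring of double covers.

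\begin{rmk}
Yoshinaga \cite[Remark 3.8]{Yos} asked whether the ring $H^*(X^{(2)},\F_2)$ is combinatorial. As observed in \cite[Section 5]{LMW}, this ring, together with the class of the double cover $X^{(4)}\to X^{(2)}$, determines $b_i(X^{(4)},\F_2)$. Take $N=4$ in Theorem \ref{main}. By the proof of Theorem \ref{covers}, no graded ring isomorphism $H^*(M_0^{(2)},\F_2)\to H^*(M_1^{(2)},\F_2)$ matches these two classes. We do not know whether the two rings are abstractly isomorphic.
\end{rmk}

\end{document}
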